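# Linearizable polynomials in the Schröder–Siegel problem over fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the conjugation of a polynomial to its linear part near an indifferent fixed point, over a complete valued field of characteristic $p>0$. Here Bruno's condition fails as soon as one small divisor is present, and Herman conjectured that the conjugating series then usually diverges. We prove that it can converge only if the polynomial is postcritically finite. Herman's conjecture follows in every degree $d$, apart from the known exception $p=d=2$. For $d<p$ there is no convergent case with small divisors, so Bruno's condition is necessary and sufficient. This bound on the degree is optimal. Divergence was previously known for quadratic polynomials and some special families.

## 1. Introduction and statement of the result

We consider Schröder's equation over a field $K$ of characteristic $p>0$, complete with respect to a nontrivial absolute value. Our aim is to find which polynomials can be conjugated to their linear part in the presence of small divisors.

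Let
$$
f(z)=\lambda z+a_2z^2+\dots+a_dz^d\in K[z],\qquad d\ge2,\quad a_d\neq0, \tag{1}
$$
where $|\lambda|=1$ and $\lambda$ is not a root of unity. There is a unique formal series $h(w)=\sum_{m\ge1}h_mw^m$ with $h_1=1$ and
$$
f(h(w))=h(\lambda w). \tag{2}
$$
We call $f$ *linearizable* if $h$ has a positive radius of convergence. As in [10], we put
$$
\beta_j=|\lambda^j-1|,\qquad \alpha_r=\min_{1\le j\le r}\beta_j,\qquad \Gamma=-\sum_{r\ge1}\frac{\ln\alpha_r}{r(r+1)} .
$$
Bruno's condition is equivalent to $\Gamma<\infty$.

Only two cases occur. Either $\beta_j=1$ for all $j\ge 1$, so that $\Gamma=0$, or there is a least $q\ge1$ with $\varepsilon=\beta_q<1$. In the second case we say that $\lambda$ *has small divisors*. This is always so when $K$ is locally compact. The number $q$ is prime to $p$, and since $(1+t)^p=1+t^p$ we have
$$
\beta_j=1\ \text{ if } q\nmid j,\qquad \beta_j=\varepsilon^{p^m}\ \text{ if } j=qp^mj',\ p\nmid j'. \tag{3}
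$$
Each block $qp^m\le r<qp^{m+1}$ then contributes the same positive amount to $\Gamma$, so $\Gamma=\infty$.

Let us recall what is known. Over $\mathbb C$, Yoccoz [19] proved that Bruno's condition is necessary for quadratic polynomials. Douady's conjecture that the same holds in every degree has recently been proved [8], [7].

Herman and Yoccoz [12] extended Siegel's theorem to ultrametric fields, and noted that its hypothesis usually fails in characteristic $p$. Herman [11] conjectured that the series $h$ then usually diverges, even for polynomials in one variable. Lindahl proved divergence for quadratic polynomials with $p$ odd and $|\lambda-1|<1$ [14]. He also proved convergence whenever $f'$ is constant [15], so the literal analogue of Douady's conjecture is false. He conjectured that no other polynomial is linearizable (see [14], [17]). Ren [17] gave a sufficient criterion for divergence and verified it for several families. To our knowledge no result covers all polynomials of arbitrary degree. The complex arguments based on small cycles are not available, because an irrationally indifferent fixed point in characteristic $p$ is always isolated among periodic points [16].

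Our starting point is the method of Giorgilli, Locatelli and Sansottera [10], which develops [9]. They control small divisors through their indexes rather than their values. They show that the worst product arising at order $s$ has the indexes $\lfloor s/k\rfloor$, $1\le k\le s$, and this gives the growth rate $e^{s\Gamma}$.

We use this count in the opposite direction. In an ultrametric field, *any* $s$ consecutive divisors have a product at least as small as that worst one. If $f$ is linearizable and $\Gamma=\infty$, this yields linear combinations of the iterates of $f$ that decay faster than any exponential, far beyond the disk of linearization. It follows that infinitely many cycles have multipliers which are $p$-adic powers of $\lambda$. The product formula then constrains the critical points.

We now state the result. A polynomial is *postcritically finite* if every zero of its derivative, in an algebraic closure of $K$, has a finite forward orbit.

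**Theorem 1.** *Assume that $\lambda$ has small divisors. If the polynomial (1) is linearizable, then it is postcritically finite.*

Over $\mathbb C$ a postcritically finite polynomial has no indifferent cycle. Theorem 1 is thus a form of Douady's conjecture that remains true in characteristic $p$.

**Corollary 2.** *Let $2\le d<p$. Then (1) is linearizable if and only if $\Gamma<\infty$, that is, if and only if $\lambda$ has no small divisors.*

**Corollary 3 (Herman's conjecture).** *Let $\lambda$ have small divisors, and let $d\ge 2$ with $(p,d)\ne(2,2)$. The vectors $(a_2,\dots,a_d)\in K^{d-1}$ for which $f$ is linearizable lie in a countable union of algebraic hypersurfaces. In particular they form a meagre set, which has Haar measure zero if $K$ is locally compact.*

Corollary 2 proves Lindahl's conjecture for $d<p$. For odd $p$ that conjecture fails at $d=p$: we show that $\lambda z(1+z^{(p-1)/e})^e$ is linearizable for every divisor $e$ of $p-1$. The converse of Theorem 1 is false, and we do not determine which postcritically finite polynomials of degree $d\ge p$ are linearizable.

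Two other ideas are borrowed. Interpolation at the powers of the multiplier is also an ingredient of the complex proof in [7]. Our use of the product formula follows the strategy of Baker, Ih and Rumely [3], with Vandermonde estimates of the kind used by Baker [2] and Benedetto [4].

Section 2 contains the formal identities. Section 3 treats the accumulation of small divisors and its consequences for periodic points. The theorem and the corollaries are proved in Section 4. An appendix contains an algebraic lemma and the examples.

## 2. Formal algorithm

We may assume that $K$ is algebraically closed as well as complete, since extending $K$ does not affect the convergence of $h$. We write $\mathcal O=\{|z|\le1\}$ and $D=\{|z|<1\}$, and $f^{\circ j}$ for the $j$-th iterate.

In Sections 2 and 3, $f=\lambda z+\dots$ is any power series in $\mathcal O[[z]]$, with $\lambda$ as above. A dilation brings a polynomial to this form.

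### 2.1 Interpolation of the iterates

Let $T$ be the linear operator $Tg=g\circ f$. We define
$$
P_0=1,\qquad P_s(X)=\prod_{j=1}^s(X-\lambda^j),\qquad g_s=P_s(T)\,z .
$$
The series $g_s$ is a linear combination of $z,f,\dots,f^{\circ s}$ with coefficients in $\mathcal O$. Hence $g_s\in\mathcal O[[z]]$.

**Lemma 4.** *The following identities hold.*

(i) $g_s(h(w))=\sum_{m>s}P_s(\lambda^m)\,h_mw^m$.

(ii) *If $x\in D$ is a fixed point with multiplier $\mu$, then $g_s'(x)=P_s(\mu)$.*

(iii) *If $\lambda=1+t$ with $0<|t|<1$ and $N=p^n$, there are $c_0,\dots,c_N\in\mathcal O$ such that*
$$
f^{\circ N}(z)-z=\sum_{s=0}^Nc_s\,t^{N-s}g_s(z).
$$

*Proof.* (i) By (2) we have $f^{\circ j}(h(w))=\sum_m\lambda^{jm}h_mw^m$. Moreover $P_s(\lambda^m)=0$ for $1\le m\le s$.

(ii) This follows from $(f^{\circ j})'(x)=\mu^j$.

(iii) Since $|\lambda^j-1|\le|t|$, the polynomials $t^{-s}P_s(1+tY)$ are monic of degree $s$ with coefficients in $\mathcal O$. So $Y^N$ is an $\mathcal O$-linear combination of them, which means
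$$
(X-1)^N=\sum_{s=0}^N c_st^{N-s}P_s(X).
$$
In characteristic $p$ the left-hand side equals $X^N-1$. Put $X=T$ and apply both sides to $z$. ∎

### 2.2 Powers of the multiplier and ramification numbers

Let $\lambda=1+t$ with $0<|t|<1$. The map $j\mapsto\lambda^j$ extends to a continuous injective homomorphism $\sigma\mapsto\lambda^\sigma$ from $\mathbb Z_p$ into $1+t\,\mathbb F_p[[t]]\subset K$. Its image is the closure of $\{\lambda^j: j\ge1\}$. The next lemma is known [1]; a short proof is in Appendix A.1.

**Lemma 5.** *If $\sigma_1,\dots,\sigma_k\in\mathbb Z_p$ are linearly independent over $\mathbb Z$, then $\lambda^{\sigma_1},\dots,\lambda^{\sigma_k}$ are algebraically independent over $\mathbb F_p$.*

Now let $u=z+O(z^2)$ be a power series over a perfect field of characteristic $p$. Its *ramification numbers* are
$$
i_n=\operatorname{ord}_0\bigl(u^{\circ p^n}(z)-z\bigr)-1 .
$$
We need the following published result.

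**Proposition 6 (Sen [18]; Laubie and Saïne [13]).** *Assume that all $i_n$ are finite. If $p\mid i_0$, then $i_n=p^ni_0$ for all $n$. If $p\nmid i_0$ and $i_1<(p^2-p+1)\,i_0$, then for all $n$*
$$
i_n=i_0+\frac{p^n-1}{p-1}\,(i_1-i_0).
$$

Applying this to each iterate $u^{\circ p^m}$ gives the form we shall use:
$$
\text{if } i_n/p^n\to\infty,\ \text{ then }\ i_{m+1}\ge(p^2-p+1)\,i_m\ge(p+1)\,i_m\ \text{ for all } m\ge0. \tag{4}
$$

## 3. Quantitative estimates

The main result of this section is Proposition 9. It describes the periodic points of a linearizable series in the whole disk $D$.

### 3.1 Norms and Cauchy estimates

For $g=\sum_j b_jz^j$ put $\|g\|_R=\sup_j|b_j|R^j$. Let $g\in\mathcal O[[z]]$ and $0<r\le R<1$. Then
$$
\|g\|_R\le\|g\|_r^{\,\theta},\qquad \theta=\frac{\ln R}{\ln r}\in(0,1], \tag{5}
$$
because $|b_j|R^j=|b_j|^{1-\theta}(|b_j|r^j)^\theta$. We also have $|g'(x)|\le\|g\|_R/R$ for $|x|\le R$.

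By the theory of Newton polygons, the number $Z$ of zeros of $g\neq 0$ in $|z|\le R$, counted with multiplicity, is the largest index at which $\|g\|_R$ is attained. Hence
$$
\|g\|_{R'}\ge(R'/R)^Z\,\|g\|_R\qquad\text{for } R<R'<1. \tag{6}
$$
If the reduction of $g$ to the residue field is not zero, its order at $0$ is the number of zeros of $g$ in $D$.

### 3.2 Accumulation of small divisors

We introduce the product
$$
A_s=\prod_{k=1}^s\alpha_{\lfloor s/k\rfloor}.
$$
Its indexes form the extremal set denoted by $\{s\}\cup I_s^*$ in [10]. We define $\beta_j=|\lambda^j-1|$ for all $j\in\mathbb Z$.

**Lemma 7.**

(i) *The product of the $\beta_j$ over any $s$ consecutive integers $j$ is at most $A_s$.*

(ii) $\beta_1\cdots\beta_s=A_s$.

(iii) *If $\Gamma=\infty$, then $A_s^{1/s}\to0$.*

*Proof.* We have $\beta_{-j}=\beta_j$ and $\beta_{i+j}\le\max(\beta_i,\beta_j)$. So the sets
$$
\{j:\beta_j\le\alpha_r\}\qquad\text{and}\qquad\{j:\beta_j<\alpha_r\}
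$$
are subgroups of $\mathbb Z$. Fix $k\in\{1,\dots,s\}$ and put $r=\lfloor s/k\rfloor$.

(i) The first subgroup contains one of $1,\dots,r$. It therefore contains at least $\lfloor s/r\rfloor\ge k$ of any $s$ consecutive integers. Thus the $k$-th smallest factor of the product is at most $\alpha_{\lfloor s/k\rfloor}$. Multiply over $k$.

(ii) The second subgroup contains none of $1,\dots,r$. It therefore contains at most $s/(r+1)<k$ of the integers $1,\dots,s$. Thus the $k$-th smallest of $\beta_1,\dots,\beta_s$ is at least $\alpha_{\lfloor s/k\rfloor}$. Combine this with (i).

(iii) The index $r$ occurs in $A_s$ exactly $\lfloor s/r\rfloor-\lfloor s/(r+1)\rfloor$ times, and $\alpha_r\le1$. So for every $r_0$
$$
\liminf_{s\to\infty}\Bigl(-\frac{\ln A_s}{s}\Bigr)\ge-\sum_{r\le r_0}\frac{\ln\alpha_r}{r(r+1)} .
$$
Let $r_0\to\infty$. ∎

By Lemma 4(i), the coefficient of $z^{s+1}$ in $g_s$ is $P_s(\lambda^{s+1})h_{s+1}$, and it lies in $\mathcal O$. Lemma 7(ii) then gives
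$$
|h_{s+1}|\le 1/A_s . \tag{7}
$$
This is the ultrametric counterpart of the estimate in [10]. The next lemma uses the count in the other direction.

### 3.3 Decay lemma and periodic points

**Lemma 8.** *Assume that $\lambda$ has small divisors and that $f$ is linearizable. Then for every $R<1$*
$$
\lim_{s\to\infty}\|g_s\|_R^{1/s}=0 .
$$

*Proof.* Choose $r<R$ so small that $\|h\|_r\le r$ and $\|h^{-1}\|_r\le r$, where $h^{-1}$ is the inverse under composition. By Lemma 7(i), for every $m$,
$$
|P_s(\lambda^m)|=\beta_{m-1}\cdots\beta_{m-s}\le A_s .
$$
Lemma 4(i) gives $\|g_s\circ h\|_r\le A_s$. Composing with $h^{-1}$ gives $\|g_s\|_r\le A_s$. By (5) we obtain $\|g_s\|_R\le A_s^\theta$, with $\theta>0$ independent of $s$. Since $\Gamma=\infty$, Lemma 7(iii) concludes the proof. ∎

**Proposition 9.** *Let $f\in\mathcal O[[z]]$ be linearizable, with $\lambda=1+t$ and $0<|t|<1$.*

(i) *Every periodic point in $D$ whose period is a power of $p$ has multiplier $\lambda^\sigma$ for some $\sigma\in\mathbb Z_p\setminus\{0\}$.*

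(ii) *Assume that the ramification numbers $i_n$ of the reduction of $f$ are finite. Then $i_n/p^n\to\infty$, and for every $n\ge1$ the disk $D$ contains at least $(p+1)^{n-1}$ distinct points of exact period $p^n$.*

*Proof.* Put $F_n=f^{\circ p^n}(z)-z$. By Lemma 8 the number $C_R=\sup_s|t|^{-s}\|g_s\|_R$ is finite for every $R<1$. Lemma 4(iii) gives
$$
\|F_n\|_R\le C_R\,|t|^{p^n}\qquad\text{for all } n. \tag{8}
$$
The linear coefficient of $F_n$ is $t^{p^n}$, so $\|F_n\|_R\ge R\,|t|^{p^n}$. Combining this with (6), and with (8) at a radius $R'\in(R,1)$, we see that the number of zeros of $F_n$ in $|z|\le R$, with multiplicity, is bounded independently of $n$.

(i) Let $x\in D$ have period $N=p^m$ and multiplier $\mu$. Apply Lemmas 4(ii) and 8 to the linearizable series $f^{\circ N}$, which fixes $x$. We get
$$
\Bigl(\prod_{j=1}^s|\mu-\lambda^{Nj}|\Bigr)^{1/s}\longrightarrow0 .
$$
Hence $\inf_j|\mu-\lambda^{Nj}|=0$, and so $\mu=\lambda^\sigma$ with $\sigma\in\mathbb Z_p$.

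Suppose that $\mu=1$. If a series has the form $y+by^{l}+\dots$ with $l\ge2$, its $p$-th iterate has the form $y+O(y^{l+1})$. Taking $y=z-x$, we see that the multiplicity of $x$ as a zero of $F_n$ increases strictly with $n\ge m$. This contradicts the bound on the number of zeros. Thus $\sigma\ne0$.

(ii) The coefficient of $z^{i_n+1}$ in $F_n$ has absolute value one. So (8) gives $R^{\,i_n+1}\le C_R|t|^{p^n}$, and therefore
$$
\liminf_{n\to\infty}\frac{i_n}{p^n}\ge\frac{\ln|t|}{\ln R}.
$$
Letting $R\to1$ gives $i_n/p^n\to\infty$. By (4) we have $i_{n}\ge(p+1)i_{n-1}$ for all $n\ge 1$, and $i_0\ge1$.

At a point of period $p^m\le p^n$ we have $F_n'=(\mu-1)^{p^{n-m}}$, which is not zero by (i). So $F_n$ has exactly $i_n+1$ distinct zeros in $D$. The number of those with exact period $p^n$ is $i_n-i_{n-1}\ge i_{n-1}\ge(p+1)^{n-1}$. ∎

In particular, a series with $0<|\lambda-1|<1$ whose reduction satisfies $i_n=O(p^n)$ is never linearizable. This applies to the minimally ramified series studied in [16].

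## 4. Proof of the main theorem

Let the polynomial (1) be linearizable, and let $\lambda$ have small divisors. The iterate $f^{\circ q}$ is linearizable too, and if it is postcritically finite then so is $f$. We may therefore assume $|\lambda-1|<1$.

After a dilation we have $\max_{i\ge2}|a_i|=1$. The reduction of $f$ is then a polynomial of degree at least two. Its ramification numbers are finite, so Proposition 9 applies. Periods and multipliers are unchanged by dilations, so from now on we take $f$ **monic**.

We argue by contradiction. Let $c$ be a zero of $f'$ with an infinite orbit.

### 4.1 Passage to a function field

Consider the multipliers $\lambda^\sigma$ of the cycles given by Proposition 9. They are algebraic over the field generated by the coefficients of $f$, which has finite transcendence degree over $\mathbb F_p$. By Lemma 5 their exponents $\sigma$ span a finite-dimensional vector space over $\mathbb Q$. Hence there are finitely many of these multipliers, say $y_1,\dots,y_e$, such that every one of them satisfies a relation
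$$
\mu^{b}=y_1^{b_1}\cdots y_e^{b_e},\qquad b\ge1,\quad b_i\in\mathbb Z. \tag{9}
$$

Let $F\subset K$ be the field generated over $\mathbb F_p$ by $c$, the $y_i$ and the coefficients of $f$. Let $\bar F\subset K$ be its algebraic closure. The field $F$ is infinite, because $\lambda$ is transcendental over $\mathbb F_p$. It is the function field of a normal projective variety over $\mathbb F_p$. Each prime divisor $v$ of this variety defines an ultrametric absolute value $|a|_v=\exp(-\deg v\cdot\operatorname{ord}_va)$.

We use two standard facts (for the first, see [5, §1.4]).

* For $a\in F^*$ we have $|a|_v=1$ for all but finitely many $v$, and $\sum_v\ln|a|_v=0$. This is the product formula.
* If $\rho_v=1$ for all but finitely many $v$, the set $\{a\in F:|a|_v\le\rho_v\text{ for all }v\}$ is finite. Indeed, it lies in the space of global sections of a divisor, which has finite dimension over $\mathbb F_p$.

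We fix one extension of each $|\cdot|_v$ to $\bar F$. The product formula also holds for nonzero elements fixed by $\operatorname{Aut}(\bar F/F)$, since some $p^j$-th power of such an element lies in $F$.

Write $a_1=\lambda$, and put
$$
\rho_v=\max\bigl(1,\ \max_{i<d}|a_i|_v^{1/(d-i)}\bigr),\qquad G_v=\lim_{j\to\infty}d^{-j}\ln^+|f^{\circ j}(c)|_v .
$$
If $|z|_v>\rho_v$, then $|f(z)|_v=|z|_v^d$. Hence periodic points satisfy $|x|_v\le\rho_v$. Moreover $G_v\ge0$, and $G_v=0$ if and only if the orbit of $c$ stays in $|z|_v\le\rho_v$.

Let $S$ be a finite set of places outside which $\rho_v=1$, $|c|_v\le1$ and $|y_i|_v=1$ for all $i$.

Let $\Omega_n\subset\bar F$ consist of the points of exact period $N=p^n$ given by Proposition 9, together with all their conjugates over $F$. Every point of $\Omega_n$ has exact period $N$, and its multiplier satisfies (9). The cardinality $M$ of $\Omega_n$ is at least $(p+1)^{n-1}$, so
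$$
\eta_n=\frac{N\ln M}{M}\longrightarrow0 . \tag{10}
$$
Writing $\Omega_n=\{x_1,\dots,x_M\}$, we set
$$
V=\prod_{i<j}(x_j-x_i),\qquad Q=\prod_i(x_i-c).
$$
Both $V^2$ and $Q$ are nonzero and fixed by $\operatorname{Aut}(\bar F/F)$.

Let $v\notin S$ and $x\in\Omega_n$. Along the cycle of $x$ all values of $f'$ have absolute value at most one. By (9) their product has absolute value one. So $|f'(x)|_v=1$. Since $f'(z)/(z-c)$ has $v$-integral coefficients, we conclude that $|x-c|_v=1$. Thus
$$
|Q|_v=1,\qquad |V|_v\le1\qquad\text{for } v\notin S. \tag{11}
$$

### 4.2 Estimates at the remaining places

Below, $C$ and $L$ denote positive constants independent of $n$.

**Lemma 10.** *For $v\in S$ and all large $n$, every $x\in\Omega_n$ satisfies $|x-c|_v\ge e^{-LN}$.*

*Proof.* We omit the subscript $v$ on absolute values. Let $\Delta$ be the disk $|z|\le\max(\rho_v,|c|)$. Since $f'(c)=0$, there is $\ell>1$ such that for $z,x\in\Delta$
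$$
|f(z)-f(x)|\le\ell\,|z-x|,\qquad |f(z)-f(x)|\le\ell\max(|z-c|,|x-c|)\,|z-x| .
$$
Suppose that $x$ has period $N$ and $\delta=|x-c|<\ell^{-N}$. Let $|z-x|\le\delta$. Use the second inequality once and then the first one repeatedly. This gives
$$
|f^{\circ j}(z)-f^{\circ j}(x)|\le\ell^j\delta\,|z-x|<1,\qquad 1\le j\le N,
$$
and shows at each step that $f^{\circ j}(z)$ remains in $\Delta$.

Hence $f^{\circ N}$ contracts the disk $|z-x|\le\delta$ towards $x$. This disk contains $c$, so the orbit of $c$ converges to the cycle of $x$. That can happen for at most one cycle, and hence for at most one $n$. Take $L=\ln\ell$. ∎

For an integer $m\ge0$ with expansion $m=\sum_jm_jd^j$ in base $d$, define
$$
B_m(z)=\prod_j\bigl(f^{\circ j}(z)\bigr)^{m_j},\qquad f^{\circ0}(z)=z .
$$
This polynomial is monic of degree $m$. For $m\le M$ it has at most $C\ln M$ factors. Therefore
$$
|B_m(x)|_v\le M^C\qquad\text{for } x\in\Omega_n,\ m\le M,\ v\in S. \tag{12}
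$$
We have $V=\det\bigl(B_m(x_i)\bigr)$, with $0\le m<M$ and $1\le i\le M$. So $\ln|V|_v\le CM\ln M$ for every $v\in S$. The product formula and (11) turn these upper bounds into the lower bound
$$
\ln|V|_v\ge-CM\ln M\qquad\text{for } v\in S. \tag{13}
$$

**Lemma 11.** *For every $v\in S$,*
$$
\liminf_{n\to\infty}\frac{\ln|Q|_v}{M}\ge G_v .
$$

*Proof.* Let $1\le k<M$. Put $B=B_{M-k}$ if $G_v>0$, and $B=1$ if $G_v=0$. We claim that in both cases
$$
\ln|B(c)|_v\ge(M-k)G_v-C\ln M. \tag{14}
$$
This is clear if $G_v=0$. If $G_v>0$, then $\ln|f^{\circ j}(c)|_v=d^jG_v$ for all large $j$. No $f^{\circ j}(c)$ is zero, because $0$ is fixed and the orbit of $c$ is infinite. So $\ln|f^{\circ j}(c)|_v\ge d^jG_v-C$ for all $j\ge0$, and (14) follows.

Consider the following $M$ polynomials, all of degree less than $M$:
$$
B(z)(z-c)^j\quad(0\le j<k),\qquad B_m(z)(z-c)^k\quad(0\le m<M-k).
$$
Their matrix in the basis $(z-c)^i$, $0\le i<M$, is block triangular. The first diagonal block is triangular, with $B(c)$ repeated $k$ times on the diagonal. The second is triangular with ones on the diagonal. Hence the matrix of their values at $x_1,\dots,x_M$ has determinant $\pm B(c)^kV$.

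Divide the row of $x_i$ by $(x_i-c)^k$, for each $i$. The determinant becomes $\pm B(c)^kV/Q^k$. By (12) and Lemma 10, the entries of $k$ columns are now bounded by $M^Ce^{kLN}$, and those of the other columns by $M^C$. The ultrametric inequality gives
$$
k\ln|B(c)|_v+\ln|V|_v-k\ln|Q|_v\le CM\ln M+k^2LN .
$$
Inserting (13) and (14), we obtain
$$
\frac{\ln|Q|_v}{M}\ge\Bigl(1-\frac kM\Bigr)G_v-C\,\frac{\ln M}{k}-L\,\frac{kN}{M}.
$$
Choose $k=\lceil\sqrt{M\ln M/N}\,\rceil$. Then
$$
\frac{\ln M}{k}\le\sqrt{\eta_n},\qquad \frac kM\le\frac{kN}{M}\le\sqrt{\eta_n}+\frac NM .
$$
By (10) these quantities tend to zero. In particular $k<M$ for large $n$, and the lemma follows. ∎

### 4.3 End of the proof

The product formula and (11) give $\sum_{v\in S}\ln|Q|_v=0$ for every $n$. By Lemma 11 we get $\sum_{v\in S}G_v\le0$, so $G_v=0$ for all $v\in S$. For $v\notin S$ the orbit of $c$ is $v$-integral.

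The orbit of $c$ therefore lies in $\{a\in F:|a|_v\le\rho_v\text{ for all }v\}$, which is a finite set. This contradicts the choice of $c$ and proves Theorem 1. ∎

### 4.4 Proof of the corollaries

*Proof of Corollary 2.* If $\lambda$ has no small divisors, then $A_s=1$ and $h$ converges by (7).

For the converse it suffices, by Theorem 1, to show that a polynomial (1) with $d<p$ is not postcritically finite. This is a known rigidity property (compare [6]); we give the argument for completeness.

Take $f$ monic, with $f'=d\prod_i(z-c_i)$. Let $F$ be the field generated by the coefficients and the $c_i$. Since $\lambda$ is transcendental over $\mathbb F_p$, there is a place $v$ of $F$ with $|\lambda|_v>1$. Then $\rho=\max_i|c_i|_v>1$, and we may assume $\rho=|c_1|_v$. The integers $1,\dots,d$ are units, so $|a_i|_v\le\rho^{d-i}$. Thus $\rho_v\le\rho$, and $c_1^{-d}f(c_1z)$ has integral coefficients. Let $u$ be its reduction. It is monic of degree $d$, with $u(0)=0$ and $u'(1)=0$.

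Suppose that $|f(c_i)|_v<\rho^d$ for all $i$. Then all $d-1$ zeros of $u'$ are zeros of $u$. If $u$ has $k$ distinct zeros, then $u'$ vanishes at them with total multiplicity exactly $d-k$, because $d<p$. Hence $k=1$. This is impossible, since $u(0)=u(1)=0$.

So $|f(c_i)|_v=\rho^d>\rho_v$ for some $i$, and the orbit of this $c_i$ is unbounded. ∎

*Proof of Corollary 3.* Put $e=2$ if $p$ is odd and $e=3$ if $p=2$, so that $e\le d$. Write $f_a$ for the polynomial with coefficients $a=(a_2,\dots,a_d)$, allowing $a_d=0$. Consider the variety
$$
W=\{(a,c):f_a'(c)=0\}
$$
over $\mathbb F_p(\lambda)$. On $W$ we have $c\ne0$, and the equation can be solved for $a_e$. Thus $W$ is irreducible of dimension $d-1$.

It contains a point at which $c$ has an infinite orbit:

* For odd $p$, take $f_a=\lambda z+z^2$ and $c=-\lambda/2$. Then $f_a(c)=-\lambda^2/4$.
* For $p=2$, take $f_a=\lambda z+\lambda z^2+z^3$ and $c=\sqrt\lambda$. Then $f_a(c)=\lambda^2$.

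In both cases the further iterates are polynomials in the transcendental element $\lambda$, of strictly increasing degree.

It follows that for $m>n\ge0$ the equation $f_a^{\circ m}(c)=f_a^{\circ n}(c)$ defines a subset of $W$ of dimension at most $d-2$. Its projection to the space of the $a$ lies in a hypersurface $H_{m,n}$. If $a_e\ne0$, then $f_a'$ has a zero. By Theorem 1, every $a$ with $f_a$ linearizable lies in $\{a_e=0\}$ or in some $H_{m,n}$. The $K$-points of a hypersurface form a closed nowhere dense set, which is Haar null when $K$ is locally compact. ∎

## Appendix A. Technicalities

### A.1 Proof of Lemma 5

An algebraic relation among the $\lambda^{\sigma_i}$ has the form $\sum_mb_m\lambda^{\tau_m}=0$, with $b_m\in\mathbb F_p$ and finitely many distinct $\tau_m\in\mathbb Z_p$. This is an identity in $\mathbb F_p[[t]]$.

For each integer $j\ge0$, the substitution $t\mapsto\lambda^j-1$ is a continuous endomorphism of this ring, and it sends $\lambda^\tau$ to $\lambda^{j\tau}$. Hence $\sum_mb_m(\lambda^{\tau_m})^j=0$ for all $j\ge 0$. The elements $\lambda^{\tau_m}$ are distinct, so Vandermonde's determinant gives $b_m=0$ for all $m$. ∎

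### A.2 Examples in degrees $p$ and $p+1$

**Proposition 12.** *Let $e$ divide $p-1$, and let $|\lambda|=1$ with $\lambda$ not a root of unity. Then*
$$
f(z)=\lambda z\bigl(1+z^{(p-1)/e}\bigr)^e
$$
*is linearizable. It has degree $p$, and its derivative $\lambda(1+z^{(p-1)/e})^{e-1}$ is not constant if $e>1$.*

*Proof.* These are the well-known quotients of additive polynomials. Choose $\nu$ with $\nu^e=\lambda$ and put $g(w)=\nu(w+w^p)$. Then $f(w^e)=g(w)^e$.

The equation $\varphi\circ g=\nu\varphi$ is solved by $\varphi(w)=\sum_{j\ge0}b_jw^{p^j}$, where
$$
b_0=1,\qquad b_j=\frac{\nu^{p^{j-1}}}{\nu-\nu^{p^j}}\,b_{j-1}.
$$
The exponents $p^j-1$ are prime to $p$. By (3), applied to $\nu$ if it has small divisors, the denominators are bounded away from zero. Hence $|b_j|\le C^j$, and $\varphi$ converges in $D$.

Write $\varphi(w)=w\,\psi(w^{p-1})$ and put $\Phi(z)=z\,\psi(z^{(p-1)/e})^e$. Then $\Phi(w^e)=\varphi(w)^e$, and therefore $\Phi\circ f=\lambda\Phi$. The series $h=\Phi^{-1}$ converges and solves (2). ∎

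Finally, the converse of Theorem 1 fails for $f=\lambda z+z^{p+1}$ with $0<|\lambda-1|<1$ (compare [15]). Here $f'(z)=f(z)/z$. So the only critical point is mapped to $0$, and $f$ is postcritically finite. On the other hand, the nonzero fixed point lies in $D$ and has multiplier $1$. By Proposition 9(i), $f$ is not linearizable.
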